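\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\oM}{\overline{M}}

\begin{document}
\title[On the Isotropic Balescu-Lenard Equation]{On the Isotropic Balescu-Lenard Equation: Large Data and Anomalous Relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Balescu-Lenard equation, Coulomb interaction, global solutions, plasma waves}

\begin{abstract}
We prove that the nonlinear Balescu-Lenard equation with Coulomb interaction has a unique global classical solution for positive isotropic data of any size with a regular tail, and that this solution converges to the Maxwellian $\mu$. The convergence can be much slower than the linearized equation or the Landau equation predicts. There are arbitrarily small, smooth, compactly supported perturbations of $\mu$ for which $\|F(t)-\mu\|_{L^1}\ge \exp(-C(\log t)^9)$ and every stretched exponential moment tends to infinity. The cause is a thin population of fast particles which heats itself through plasma waves.
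\end{abstract}
\maketitle
\tableofcontents

\section{Introduction to the Nonlinear Balescu-Lenard Equation}

Collisions in a spatially uniform plasma are screened by the plasma itself. The kinetic equation which accounts for this is
\begin{equation}\label{BL}
\frac{\partial F}{\partial t}=\nabla\cdot\int_{\R^3}{\bf B}(v,v-v^*,\nabla F)\{F_*\nabla F-(\nabla F)_*F\}\,dv^*.
\end{equation}
Here $F=F(t,v)$ with $v\in\R^3$, and a star denotes evaluation at $v^*$. For the Coulomb interaction, the kernel and the dispersion function are
\begin{gather}
{\bf B}(v,v-v^*,\nabla F)=\int_{|k|\le k_0}\frac{k\otimes k}{|k|^4}\,\frac{\delta(k\cdot[v-v^*])}{|\epsilon(k,k\cdot v,\nabla F)|^2}\,dk,\label{kernel}\\
\epsilon(k,k\cdot v,\nabla F)=1+\frac1{|k|^2}\lim_{\eta\downarrow0}\int_{\R^3}\frac{k\cdot\nabla F(w)}{k\cdot[v-w]-i\eta}\,dw.\label{eps}
\end{gather}
The cut-off $0<k_0<\infty$ is arbitrary and the other physical constants are set to one. Small wavenumbers are not cut off.

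Balescu \cite{Bal} and Lenard \cite{Len} derived \eqref{BL} in 1960. Replacing $\epsilon$ by one and discarding small wavenumbers gives the Landau equation, which is now well understood. Its solutions near Maxwellian are global and relax at a stretched exponential rate \cite{Guo,SG}. Its large solutions do not blow up \cite{GS}, and they also relax at such a rate if the data have a stretched exponential moment \cite{CDH}.

Much less is known about \eqref{BL}. After the spectral study \cite{ML}, Strain \cite{Str} analysed the linearization at
\[
\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}.
\]
He found that $\epsilon$ nearly vanishes at small wavenumbers, so that the kernel grows exponentially in velocity. He proved that linear perturbations nevertheless decay at the stretched exponential rates familiar from the Landau equation, and he proposed the nonlinear problem. For smooth potentials, Duerinckx and Winter \cite{DW} constructed global solutions near $\mu$ and local solutions away from it. Jung and Nguyen \cite{JN} extended the perturbative theory to a periodic box, and Le Bihan \cite{LB} treated a quantum model. The arguments of \cite{DW} need $\epsilon$ to be bounded away from zero, which is false in the Coulomb case. We know of no global existence theorem for large solutions of \eqref{BL}, with any potential. Numerical studies go from \cite{Dol}, for isotropic data, to \cite{CGMT}.

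This leaves two basic questions. Do large solutions exist globally and relax? And does the large difference between the Balescu-Lenard and Landau kernels show up in the behavior of solutions? We answer both for isotropic distributions, $F=F(t,|v|)$. Some restriction on large data is needed, because \eqref{kernel} diverges in general when the Penrose stability condition \cite{Pen} fails. In three dimensions every positive isotropic distribution is stable.

We measure tails against a profile
\begin{equation}\label{profile}
W(x)=\exp\left(-\int_0^x\frac{dy}{\vartheta(y)}\right),\qquad x\ge0,
\end{equation}
where $\vartheta$ is smooth, positive and concave, and $0\le\vartheta'\le 1/p$ for some $p>5/2$. We write $g\approx h$ when $g/h$ lies between two positive constants. An isotropic $F_0\in C^\infty(\R^3)$ is \emph{admissible} if, for some such profile,
\begin{equation}\label{data}
\begin{gathered}
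F_0(v)\approx W(|v|^2),\qquad |\nabla F_0(v)|\le C|v|\,\frac{W(|v|^2)}{\vartheta(|v|^2)},\\
\int_{\R^3}F_0\,dv=1,\qquad\int_{\R^3}|v|^2F_0\,dv=3 .
\end{gathered}
\end{equation}
The second line is a normalization, which can be arranged by a scaling that changes $k_0$. The first line allows finite sums of Maxwellians, the distributions $(1+|v|^2)^{-p}$ with $p>5/2$, and $\exp(-(1+|v|^2)^{s})$ with $0<s\le1$. It also allows every smooth positive isotropic modification of these on a compact set.

By a \emph{solution} we mean an isotropic $F$ which is $C^1$ in $t$ and $C^2$ in $v$ up to $t=0$, solves \eqref{BL} pointwise, and satisfies $F\approx W(|v|^2)$ on each compact time interval. Let $H(F|\mu)=\int F\log(F/\mu)\,dv$.

\begin{theorem}\label{thm:global}
For every $k_0$ and every admissible $F_0$, equation \eqref{BL} has a unique solution on $[0,\infty)$ with $F(0)=F_0$. It is smooth in $v$, it conserves mass and energy, and $H(F(t)|\mu)$ is non-increasing.
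\end{theorem}

\begin{theorem}\label{thm:relax}
Each of these solutions satisfies
\[
\lim_{t\to\infty}\int_{\R^3}(1+|v|^2)\,|F(t,v)-\mu(v)|\,dv=0 .
\]
\end{theorem}

One might expect Theorem \ref{thm:relax} to hold with a stretched exponential rate when $F_0$ has a Gaussian tail. This is false.

\begin{theorem}\label{thm:slow}
Let $0<\gamma<6/5$. There are $H_0,V_0,C>0$, depending only on $k_0$ and $\gamma$, with the following property. Let $F_0\le1$ be admissible, let $H(F_0|\mu)\le H_0$, and suppose that
\begin{equation}\label{seed}
\int_{|v|\ge V}F_0\,dv\ge\exp(-V^\gamma)\qquad\text{for one value }V\ge V_0 .
\end{equation}
Then, for all sufficiently large $t$,
\begin{equation}\label{halo}
\int_{|v|\ge t^{1/3}}F(t,v)\,dv\ge\exp\left(-C(\log t)^9\right).
\end{equation}
In particular $\|F(t)-\mu\|_{L^1}\ge\frac12\exp(-C(\log t)^9)$ for large $t$, and
\[
\lim_{t\to\infty}\int_{\R^3}\exp(|v|^\beta)F(t,v)\,dv=\infty\qquad\text{for every }\beta>0 .
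\]
\end{theorem}

\noindent{\bf Remark \ref{thm:slow}.1}. Add to $\mu$ a smooth bump of mass $e^{-V}$ in the shell $V\le|v|\le V+1$, and restore the mass and energy by a correction in the unit ball. For large $V$ the result $F_0$ satisfies the hypotheses of Theorem \ref{thm:slow}. The perturbation $F_0-\mu$ has compact support and tends to zero in every Schwartz seminorm as $V\to\infty$. Under the linearized Balescu-Lenard equation it decays like $\exp(-\lambda t^{2/3})$ \cite[Theorem 1]{Str}. Under the nonlinear Landau equation the relative entropy is $O(\exp(-ct^{1/7}(\log t)^{-6/7}))$ \cite[Theorem 2]{CDH}. Under \eqref{BL} there is no stretched exponential rate at all. These perturbations are not small relative to $\sqrt\mu$, and Theorem \ref{thm:slow} says nothing about those that are. We do not claim that the exponent $9$ is sharp.

\medskip
The mechanism can be read from the reduced equation of Section \ref{sec:disp}. With $x=|v|^2$ and $f=2\pi F$, it is
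\[
\sqrt x\,f_t=\partial_x(af_x+bf),\qquad a=\int_0^x\kappa T\,dy,\qquad b=\int_0^x\kappa\,dy,
\]
where $T=f^{-1}\int_x^\infty f$ is a local temperature. For the Landau equation $\kappa$ is a multiple of $\sqrt x f$, so few particles produce little diffusion. For \eqref{BL}, resonance with plasma waves makes $\kappa$ of size $1/x$ at large $x$, however small $f$ is there. Since $T$ does not depend on the amplitude of the tail, an extremely thin hot population produces strong diffusion. That fast particles set the level of the waves is known in plasma physics \cite{PS}. Theorem \ref{thm:slow} shows that the effect sustains itself for all time. It is a statement about \eqref{BL}, in which the waves adjust instantly to the resonant particles; see \cite{RO} for the physical limits of that assumption.

In Section \ref{sec:disp} we identify the dispersion function with a Stieltjes transform. In Section \ref{sec:coeff} this gives bounds on $a$ and $b$ which require no lower bound on $|\epsilon|$ and no regularity of $F$. Section \ref{sec:local} contains local existence, the $H$-theorem and uniqueness.

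The obstacle to global existence is that nothing bounds $a$ from above a priori. In Section \ref{sec:global} we find three maximum principles in which $a$ has a favorable sign, and we deduce Theorem \ref{thm:global}. The third one also limits how fast energy can travel to high velocities. That limit is just strong enough to prove Theorem \ref{thm:relax} in Section \ref{sec:entropy}. In Section \ref{sec:halo} we prove Theorem \ref{thm:slow} by induction over dyadic velocity scales.

\section{The Dispersion Function, $\epsilon(k,k\cdot v,\nabla F)$}\label{sec:disp}

For a positive isotropic $F$ put $K=k_0^2$, $x=|v|^2$ and
\[
f(x)=2\pi F(v),\qquad m(x)=\sqrt x f(x),\qquad \Phi(x)=\int_x^\infty f\,dy,\qquad T=\frac\Phi f .
\]
Then $m\,dx$ is the law of $|v|^2$, and the normalization reads $\int m=1$, $\int xm=3$. The Maxwellian becomes $f_\mu=(2\pi)^{-1/2}e^{-x/2}$. We will also use
\begin{gather*}
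M(x)=\int_0^xm\,dy,\qquad \oM(x)=\int_x^\infty m\,dy,\\
N(x)=\int_x^\infty(y-x)m\,dy,\qquad E(x)=\int_x^\infty ym\,dy .
\end{gather*}

Let $\omega\in S^2$. The integral of $F$ over the plane $\{\omega\cdot v=u\}$ is $\frac12\Phi(u^2)$. The integral of $\omega\cdot\nabla F$ over this plane is its $u$-derivative, $-uf(u^2)$. In \eqref{BL} and \eqref{eps} the plane integrals are always performed first, in this sense. For non-real $\zeta$ we get
\begin{equation}\label{psi}
\int_{\R^3}\frac{\omega\cdot\nabla F(w)}{\zeta-\omega\cdot w}\,dw=\int_\R\frac{rf(r^2)}{r-\zeta}\,dr=\Psi(\zeta^2),\qquad\Psi(z)=\int_0^\infty\frac{m(y)}{y-z}\,dy .
\end{equation}
For $x\ge0$ let $\Psi(x)=\Psi_R+i\Psi_I$ be the boundary value from the upper half plane. With $k=|k|\omega$ and $u=\omega\cdot v$, \eqref{psi} gives $|\epsilon|=|1+|k|^{-2}\Psi(u^2)|$. Since $\Psi_I=\pi m>0$ for $x>0$, and $\Psi(0)>0$, the function $\Psi$ avoids the segment $[-K,0]$. Hence
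\begin{equation}\label{jdef}
j(x)=\int_0^{k_0}\frac{d|k|}{|k||\epsilon|^2}=\frac12\int_0^K\frac{s\,ds}{|s+\Psi(x)|^2}
\end{equation}
is finite, and it is a smooth function of $\Psi(x)$. Define
\begin{equation}\label{ab}
\kappa=jm,\qquad a(x)=\int_0^x\kappa T\,dy=\int_0^xj\sqrt y\,\Phi\,dy,\qquad b(x)=\int_0^x\kappa\,dy .
\end{equation}
In spherical coordinates for $k$, the vector under the divergence in \eqref{BL} is
\begin{equation}\label{flux}
\int_{S^2}\omega\,j(u^2)\left\{\tfrac12\Phi(u^2)\,\omega\cdot\nabla F+uf(u^2)F\right\}d\omega=\frac{2\pi}{x}(aF_x+bF)\frac v{|v|}.
\end{equation}
To get the right side we used $\omega\cdot\nabla F=2uF_x$ and the variable $y=u^2$. From now on we multiply time by $4\pi$, which does not affect the theorems. Then \eqref{BL} becomes
\begin{equation}\label{main}
\sqrt x\,f_t=\partial_x(af_x+bf)=af_{xx}+(\kappa T+b)f_x+\kappa f .
\end{equation}
As an equation on $\R^3$ this is
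\begin{equation}\label{3d}
\partial_tF=\nabla\cdot\left(\frac{a}{4|v|^3}\nabla F+\frac{b}{2|v|^3}\,vF\right).
\end{equation}
Because $a_xf=\kappa\Phi=b_x\Phi$, the flux is itself a derivative:
\begin{equation}\label{second}
af_x+bf=\partial_x(af-b\Phi).
\end{equation}

Let $\mathcal Ch(x)=\int_0^\infty h(y)(y-x-i0)^{-1}dy$, so that $\Psi=\mathcal Cm$. We recall that $\mathcal C$ is bounded on $L^2$, preserves local H\"older continuity, and obeys the weak type estimate
\begin{equation}\label{weak}
|\{|\mathcal Ch|>\lambda\}|\le C_0\|h\|_{L^1}/\lambda ;
\end{equation}
see \cite{Stein}. When $\int m=1$ we also have
\begin{equation}\label{xpsi}
x\Psi(x)=-1+\mathcal C(ym)(x).
\end{equation}

\section{The Diffusion and Friction Coefficients, $a(x)$ and $b(x)$}\label{sec:coeff}

In this section $f$ is positive and continuous, and $\int m=1$. The boundary values of $\Psi$ then exist almost everywhere. We control them by the values on the negative axis,
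\[
P(x)=\Psi(-x)=\int_0^\infty\frac{m\,dy}{x+y},\qquad P_1(x)=\Psi'(-x)=\int_0^\infty\frac{m\,dy}{(x+y)^2}\le\frac{P(x)}x .
\]
The upper bounds use the Aronszajn-Donoghue formula for rank one perturbations, averaged over the coupling constant as in \cite{SW}. Here the coupling constant is $|k|^{-2}$.

\begin{lemma}\label{lem:upper}
We have $0\le\kappa\le K/2$, and
\[
b(x)\le\log(1+Kx),\qquad b(x)\le\frac{K^2x^2P_1(x)}{P(x)^2}\le\frac{K^2x}{P(x)} .
\]
\end{lemma}

\begin{proof}
By \eqref{jdef},
\begin{equation}\label{poisson}
\kappa=\frac1{2\pi}\int_0^K\frac{s\,\Psi_I\,ds}{(s+\Psi_R)^2+\Psi_I^2}\le\frac K2 .
\end{equation}
This bound does not use the value of the mass.

For $s>0$ let $\Psi_s=s-s^2/(s+\Psi)$. This function is holomorphic off $[0,\infty)$, is real on the negative axis, and maps the upper half plane to itself. Also $-iy\Psi_s(iy)\to1$ as $y\to\infty$. By Nevanlinna's theorem it is the Stieltjes transform of a probability measure $\nu_s$ on $[0,\infty)$. The absolutely continuous part of $\nu_s$ has density $s^2m/|s+\Psi|^2$. Therefore
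\[
b(x)\le\frac12\int_0^K\nu_s([0,x])\,\frac{ds}s,\qquad\nu_s([0,x])\le4x^2\Psi_s'(-x)=\frac{4x^2s^2P_1}{(s+P)^2}.
\]
Using $s+P\ge P$ gives the second bound on $b$. Using $xP_1\le P$ and $4sP\le(s+P)^2$ gives $\nu_s([0,x])\le\min(1,xs)\le2xs/(1+xs)$, and hence the first.
\end{proof}

The second part of the next lemma is the contribution of the plasma waves. It does not involve the size of $f$.

\begin{lemma}\label{lem:lower}
There are $c,L_0>0$, depending only on $K$, such that the following hold.

{\rm(i)} For each $x>0$, $j\ge c(1+P(x))^{-2}$ on a subset of $[x/2,x]$ of measure at least $x/4$. In particular $a(x)\ge c\,x^{3/2}\Phi(x)(1+P(x))^{-2}$.

{\rm(ii)} If $x\ge2/K$ and $|x\Psi(x)+1|\le\frac12$, then $\kappa(x)\ge1/(16x)$. If $\int xm=3$ and $L\ge L_0$, then $\kappa\ge1/(16L)$ on a subset of $[L/2,L]$ of measure at least $L/4$.
\end{lemma}

\begin{proof}
(i) Split $m$ at $2x$. The outer part contributes at most $3P(x)$ to $|\Psi|$ on $[0,x]$. The inner part has mass at most $3xP(x)$. By \eqref{weak} it contributes at most $12C_0P(x)$ outside a set of measure $x/4$. Now use $j\ge K^2/(4(K+|\Psi|)^2)$.

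(ii) We have $-\Psi_R\ge1/(2x)$ and $-\Psi_R+\Psi_I\le2/x\le K$. Keeping only $-\Psi_R\le s\le-\Psi_R+\Psi_I$ in \eqref{poisson} gives $\kappa\ge|\Psi_R|/8$. By \eqref{xpsi} and \eqref{weak}, the condition $|x\Psi+1|\le\frac12$ fails on a set of measure at most $6C_0$.
\end{proof}

\noindent{\bf Remark \ref{lem:lower}.1}. The profile \eqref{profile} satisfies $\vartheta\le C(1+x)$ and
\begin{equation}\label{Wbound}
e^{-s}\le\frac{W(x+s\vartheta(x))}{W(x)}\le\left(1+\frac sp\right)^{-p},\qquad x,s\ge0 .
\end{equation}
In particular $W\le C(1+x)^{-p}$. If $f\approx W$, then \eqref{Wbound} gives $T\approx\vartheta$ and $N\le C\vartheta\oM$. Also $P_1\le C/\sqrt x$, and $P\approx1$ on bounded intervals. The two lemmas then yield
\begin{equation}\label{comparable}
cb\le a\le C\vartheta b\ \text{ everywhere};\qquad a\approx x^{3/2},\quad b\le Cx^{3/2}\ \text{ on bounded intervals}.
\end{equation}
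Thus \eqref{3d} is locally uniformly parabolic with locally bounded coefficients. Moreover
\[
\partial_x(aW'+bW)=\left(\frac{a(1+\vartheta')}{\vartheta^2}-\frac{\kappa T+b}{\vartheta}+\kappa\right)W .
\]
So the upper bound $T\le C\vartheta$ alone implies, for each $x_1>0$,
\begin{equation}\label{Wbarrier}
|\partial_x(aW'+bW)|\le C(x_1)\sqrt x\,W\qquad\text{for }x\ge x_1 .
\end{equation}

\section{Local Existence, the $H$-Theorem and Uniqueness}\label{sec:local}

We use the classical theory of uniformly parabolic equations in divergence form with bounded coefficients \cite{LSU,Lie}. Weak solutions obey the comparison principle. Non-negative solutions are locally bounded in terms of their $L^1$ norm and their initial data. Bounded solutions are locally H\"older continuous, up to $t=0$ if the data are. If the coefficients are H\"older continuous and the data are smooth, the gradient is locally H\"older continuous too.

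We begin with a weighted energy estimate. Let
\[
\rho=(1+x)^{-5/4}W^{-2},\qquad\|h\|^2=\int_0^\infty\sqrt x\,\rho h^2dx .
\]

\begin{lemma}\label{lem:energy}
Let $a,b$ be generated through \eqref{ab} by a function of $(t,x)$ which has unit mass and is comparable to $W$. Let $h$ be a weak solution, in the sense of \eqref{3d}, of $\sqrt x\,h_t=\partial_x(ah_x+bh+r)$ with $h(0)=0$ and $|h|\le CW$. Then
\[
\|h(t)\|^2+\int_0^t\!\!\int\rho ah_x^2\le Ce^{Ct}\int_0^t\!\!\int\frac{\rho r^2}a .
\]
\end{lemma}

\begin{proof}
Test with $\chi_R^2\rho_nh$, where $\rho_n=\min(\rho,n)$ and $\chi_R$ cuts off between $R$ and $2R$. We have $|\rho_n'|\le C\rho_n/\vartheta$. By Young's inequality, the terms other than the dissipation and the source are bounded by
\[
C\int\chi_R^2\rho_n\left(\frac a{\vartheta^2}+\frac{b^2}a\right)h^2+\frac{Cn}{R^2}\int_R^{2R}aW^2 .
\]
The bracket is at most $Cb\le C\sqrt x$, by \eqref{comparable} and Lemma \ref{lem:upper}. The last term vanishes as $R\to\infty$. Apply Gronwall's inequality and let $R\to\infty$, then $n\to\infty$.
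\end{proof}

\begin{lemma}\label{lem:local}
Let $F_0$ be smooth and isotropic, with unit mass and $A^{-1}W\le f_0\le AW$. Then there is a solution on an interval $[0,t_0]$, where $t_0$ depends only on $K$, $W$, $A$ and a H\"older norm of $F_0$ on $\{|v|\le2\}$. Every solution with data $F_0$ has continuous $v$-derivatives of all orders.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of continuous $g(t,x)$ on $[0,t_0]\times[0,\infty)$ which have unit mass at each time and satisfy
\begin{equation}\label{band}
(4A)^{-1}W\le g\le4AW .
\end{equation}
It is convex and closed in the uniform norm. Given $g\in\mathcal K$, form $a$ and $b$. Solve the linear equation \eqref{3d} in $\{x<n\}$ with initial and lateral data $F_0$, and call the solution $g_n$.

As long as $g_n$ obeys \eqref{band}, the H\"older estimate gives $|g_n-f_0|\le Ct^\beta$ on $x\le1$, for some $\beta>0$. So $(2A)^{-1}W\le g_n\le2AW$ there if $t_0$ is small. On $1\le x\le n$, \eqref{Wbarrier} and comparison give $(2A)^{-1}e^{-Ct}W\le g_n\le2Ae^{Ct}W$. If $e^{Ct_0}<2$, then \eqref{band} holds strictly and so persists up to $t_0$.

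A subsequence of $g_n$ converges to a solution $\tilde g$ on the whole space which obeys \eqref{band}. It is the only one, by Lemma \ref{lem:energy}. It has unit mass, because
\[
\frac d{dt}\int\chi_R\sqrt x\,\tilde g=\int\{(a\chi_R')_x-b\chi_R'\}\tilde g\to0\qquad(R\to\infty).
\]
The map $g\mapsto\tilde g$ has precompact range in $\mathcal K$, by the H\"older estimates and \eqref{band}. It is also continuous. Indeed, uniform convergence in $\mathcal K$ gives convergence of $\Psi$ in $L^2$, and so bounded convergence in measure of $\kappa$. The coefficients then converge, and every limit of the images solves the limiting linear problem. Schauder's theorem gives a fixed point $f$.

For regularity, suppose that the $v$-derivatives of $F$ up to order $n\ge0$ are locally H\"older continuous in $(t,v)$. We claim that the same holds for $\Psi((u-i0)^2)$ as a function of $(t,u)$. By \eqref{psi}, this is clear for the contribution of a bounded range of $y$. The remaining contribution and its $u$-derivatives have the form $\int\varphi m$, with $\varphi$ smooth and $|\varphi''|\le C(1+y)^{-3}$. By \eqref{second} they have bounded time derivative $\int\varphi''(af-b\Phi)$. This proves the claim, and the same argument applies to $\Phi(u^2)$.

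Since $\Psi$ avoids $[-K,0]$, the coefficients on the left of \eqref{flux} have $n$ H\"older continuous derivatives, and the diffusion matrix there is positive definite. The gradient estimate, applied to difference quotients, gives the hypothesis for $n+1$. By induction $F$ is smooth in $v$, and \eqref{BL} holds pointwise.
\end{proof}

From now on $F_0$ is admissible. A smooth isotropic function is a smooth function of $x\ge0$, so $f$ is smooth up to $x=0$. Define $H(t)=H(F(t)|\mu)$ and
\begin{equation}\label{Ddef}
D=\int_0^\infty\kappa(y)d(y)\,dy,\qquad d(y)=T(y)\int_y^\infty f\left(\frac{f_x}f+\frac1{T(y)}\right)^2dx .
\end{equation}
Expanding the square gives $d(y)=T(y)\int_y^\infty f_x^2/f-f(y)$. For $\lambda>0$, let $U_\lambda(r)=r\log r$ for $r\le\lambda$, and continue $U_\lambda$ by its tangent line for $r>\lambda$.

\begin{lemma}\label{lem:H}
Every solution conserves mass and energy, and
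\begin{equation}\label{MN}
M_t=-\oM_t=af_x+bf,\qquad N_t=af-b\Phi .
\end{equation}
On compact time intervals $\iint\rho af_x^2<\infty$. In the integrated sense, $H'=-D$ and
\begin{equation}\label{Hlambda}
\frac d{dt}\int\sqrt x\,U_\lambda(f)\,dx=\int_0^\infty\kappa(y)\left[\min(f(y),\lambda)-T(y)\int_y^\infty{\bf 1}_{f<\lambda}\frac{f_x^2}f\,dx\right]dy .
\end{equation}
\end{lemma}

\begin{proof}
Integrating \eqref{main} twice from $x=0$ and using \eqref{second}, we get
\[
\partial_t\int_0^x(x-y)m\,dy=af-b\Phi .
\]
The integral equals $x\int m-\int ym+N(x)$. The right side is $O(x^2W)$ by \eqref{poisson}, so it vanishes as $x\to\infty$. This gives both conservation laws and \eqref{MN}.

Next apply Lemma \ref{lem:energy} to $h=f-f_0$, with $r=af_0'+bf_0$. By \eqref{data} and \eqref{comparable}, $\rho r^2/a\le C(1+x)^{-5/4}b$, which is integrable. Hence
\begin{equation}\label{finite}
\sup_t\|f-f_0\|<\infty,\qquad\iint\rho af_x^2<\infty .
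\end{equation}
Finally, multiply \eqref{main} by $\chi_RU_\lambda'(f)$. By \eqref{finite} and Cauchy-Schwarz, the term containing $\chi_R'$ vanishes as $R\to\infty$. What remains is
\[
-\int a{\bf 1}_{f<\lambda}f_x^2/f-\int b\,\partial_x\min(f,\lambda).
\]
Insert \eqref{ab} and use Fubini's theorem to get \eqref{Hlambda}. Taking $\lambda>\sup f$ and using the conservation laws gives $H'=-D$.
\end{proof}

For uniqueness we must keep $\Psi$ away from the endpoint $-K$ at large $x$. We do this by first finding its asymptotics.

\begin{lemma}\label{lem:unique}
Two solutions with the same admissible data coincide.
\end{lemma}

\begin{proof}
We work on a compact time interval. Let $f$ be a solution and $x\ge3$. Test the last form of \eqref{main}, divided by $\sqrt y$, with $-(\chi^2f_y)_y$, where $\chi$ localizes to $|y-x|\le2$. There $a$, $1/a$, $\kappa T$, $b$ and $\kappa$ are bounded by powers of $x$. By \eqref{finite} and \eqref{data} we obtain $\int_{x-1}^{x+1}f_y^2\,dy\le Cx^n$ for some fixed $n$. So $ym$ has a local $C^{1/2}$ norm of polynomial growth, and also $ym\le C/y$.

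Split the integral $\mathcal C(ym)(x)$ at $|y-x|=x^{-n'}$ and $|y-x|=x/2$, with $n'$ large. This gives $|\mathcal C(ym)(x)|\le Cx^{-1}\log x$. By \eqref{xpsi} there is $X$ such that
\begin{equation}\label{psifar}
|x\Psi(x)+1|\le\tfrac12,\qquad\vartheta(x)\le x/2\qquad\text{for }x\ge X .
\end{equation}
Evaluating \eqref{poisson} gives $2\pi\kappa=\operatorname{Im}\{\Psi\log(1+K/\Psi)\}$. With Lemma \ref{lem:lower}(ii) and $\Psi_I\le Cx^{-2}$, and after enlarging $X$, we get $\kappa\approx1/x$ for $x\ge X$. Since $\vartheta(x/2)\ge\vartheta(x)/2$, we also get $a\ge c\vartheta$ there.

Now let $f_1,f_2$ be two solutions, let $h=f_1-f_2$, and denote other differences by brackets, as in $[a]=a_1-a_2$. Then $\|h\|$ is finite by \eqref{finite}. Lemma \ref{lem:energy} applies with coefficients $a_1,b_1$ and $r=[a]f_{2,x}+[b]f_2$. Since $\rho\ge c(1+x)^{15/4}$, \eqref{xpsi} and Cauchy-Schwarz give
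\begin{equation}\label{diffs}
\|(1+x)[\Psi]\|_{L^2}+\sup|[\Phi]|+\int_1^\infty\frac{|h|}{xW}\,dx\le C\|h\| .
\end{equation}

On $[0,X]$ both $\Psi_1$ and $\Psi_2$ stay in a compact subset of $\mathbb C\setminus[-K,0]$, so $|[j]|\le C|[\Psi]|$. By \eqref{ab} and \eqref{diffs}, $|[a]|+|[b]|\le Cx^{3/4}\|h\|$. Thus $r^2/a_1\le C\|h\|^2$ on $[0,X]$.

On $[X,\infty)$, \eqref{psifar} and the formula for $\kappa$ give $|[\kappa]|\le C|[\Psi]|\log x$. Hence $\int_X^\infty|[\kappa]|\le C\|h\|$. Also $|[T]|\le C(\vartheta|h|+|[\Phi]|)/W$. By \eqref{psifar}, $yW$ is decreasing and $(\vartheta/(yW))'\ge1/(2yW)$. Fubini's theorem then yields
\[
\int_X^x\frac{|[\Phi]|}{yW}\,dy\le\int_X^\infty|h(z)|\int_X^{\min(x,z)}\frac{dy}{yW}\,dz\le2\vartheta(x)\int_X^\infty\frac{|h|}{zW}\,dz .
\]
Together with \eqref{diffs}, this shows that $|[a]|\le C\vartheta\|h\|$ and $|[b]|\le C\|h\|$ on $[X,\infty)$. As $a_1,a_2\ge c\vartheta$ there, we conclude that
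\[
\int\frac{\rho r^2}{a_1}\le C\|h\|^2\left(1+\int\rho a_2f_{2,x}^2\right).
\]
The last factor is integrable in time by \eqref{finite}. Gronwall's inequality gives $h=0$.
\end{proof}

\section{Three Maximum Principles and Global Existence}\label{sec:global}

Let $f$ be a solution on $[0,t_*)$. The bound $H(t)\le H(0)$ makes $m(t)$ uniformly integrable. So there is $x_0\in(0,\frac12]$, depending only on an upper bound for $H(0)$, such that $\oM(t,2x_0)\ge\frac12$. H\"older's inequality gives $\oM^3\le3\Phi^2$, and Markov's inequality gives $\oM(12)\le\frac14$. Therefore, at all times,
\begin{equation}\label{bulk}
\Phi(2x_0)\ge\tfrac15,\qquad\max_{[2x_0,12]}f\ge2\lambda_0,\qquad\lambda_0=\tfrac1{250}.
\end{equation}
These bounds remain true if $x_0$ is decreased. By Jensen's inequality, $P(x)\ge\frac14$ for $x\le1$.

The first principle excludes concentration at $v=0$. Barriers for the mass function $M$ were used for the radial Landau equation by Gualdani and Guillen \cite{GG}. Here the argument closes because screening weakens the friction wherever mass accumulates.

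\begin{lemma}\label{lem:mass}
We have $M(t,x)\le Ce^{Ct}x^{3/2}$, with $C$ independent of $t_*$. There is $H_0\in(0,1]$, depending only on $K$, such that if $F_0\le1$ and $H(0)\le H_0$, then $M(t,x)\le C(K)x^{3/2}$.
\end{lemma}

\begin{proof}
For $0<\delta\le x_0$ and a small $\eta=\eta(K)$, let
\[
g(x)=\frac\eta{\sqrt{\delta(\delta+x)}},\qquad B(x)=\int_0^x\sqrt y\,g\,dy,\qquad\text{so that}\quad\tfrac23x^{3/2}g\le B\le\frac{\eta}\delta x^{3/2}.
\]
Suppose $M\le2B$ at some time. Then $P_1(x)=2\int M(y)(x+y)^{-3}dy\le C\eta/(\delta\sqrt x)$. For $x\le\delta$, Lemmas \ref{lem:upper} and \ref{lem:lower}(i) and \eqref{bulk} give $b/a\le C\sqrt xP_1\le C\eta/\delta$, while $-g'/g\ge1/(4\delta)$. We fix $\eta$ so small that
\begin{equation}\label{inner}
ag'+bg<0\qquad\text{on }(0,\delta]\quad\text{whenever }M\le2B .
\end{equation}
At a point $x\ge\delta$ where $M\ge B$, we have $P\ge B/(2x)$ and $B\ge\eta\sqrt x/3$. Lemma \ref{lem:upper} then gives
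\begin{equation}\label{outer}
ag'+bg<\frac{2K^2x^2g}B\le3K^2\sqrt x\le\frac{9K^2}\eta B .
\end{equation}

Since $B\ge\frac13\eta\delta^{-1/2}\min(x^{3/2},1)$, we can choose $\delta_0$ so that $M(0)\le B$ when $\delta=\delta_0$. Let $\delta(t)=\delta_0\exp(-18K^2t/\eta)$, so that $B_t\ge9K^2B/\eta$. Consider an interval $[0,t_1]$ on which $M\le2B$. If $M-B$ had a positive maximum there, it would be attained with $t,x>0$. At that point $f=g$ and $f_x\le g'$, so $B_t\le M_t\le ag'+bg$. This contradicts \eqref{inner} or \eqref{outer}. Thus $M\le2B$ improves to $M\le B$. Since $\sup_xM/B$ is continuous in time, $M\le B$ on $[0,t_*)$.

Now let $F_0\le1$ and $H(0)\le1$. Then $x_0$ and $\delta_0$ can be chosen to depend only on $K$. We may also assume that $B$, with $\delta=\delta_0$, is at least twice the mass function of $\mu$. Keep $\delta=\delta_0$ fixed in time. By the Csisz\'ar-Kullback inequality, $M\le\frac12B+\sqrt{2H_0}$. For small $H_0$ this gives $M\le B$ on $x\ge\delta_0$. So the argument above needs only \eqref{inner}.
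\end{proof}

The second principle prevents deep gaps in $f$, where $T$ would be large. It doubles the variables, a classical device for parabolic equations in one dimension; see \cite{AC}.

\begin{lemma}\label{lem:twopoint}
There is $C$, independent of $t_*$, such that
\[
\min(f(t,y),\lambda_0)\le Ce^{Ct}f(t,x)\qquad\text{for all }0\le x\le y .
\]
\end{lemma}

\begin{proof}
Let $A^{-1}W\le f_0\le AW$, let $\nu>K/\sqrt{x_0}$, and put $Q(t)=2A^2e^{\nu t}$. For $\eta>0$ consider
\[
\sup_{x\le y}\frac{\min(f(t,y),\lambda_0)}{f(t,x)+\eta}.
\]
This is continuous in $t$ and is initially at most $A^2$. Suppose it first equals $Q$ at time $t$. Since $Q>1$ and $f$ vanishes at infinity, it is attained at a pair $x<y$. We may take $y$ to maximize $f(t)$ on $[x,\infty)$, and then $x$ minimizes $f(t)$ on $[0,y]$.

By \eqref{main}, $f_t(x)\ge0$. This includes the case $x=0$, where \eqref{main} reads $f_t=j(\Phi f_x+f^2)$. Thus $Q(f(x)+\eta)$ has logarithmic time derivative at least $\nu$.

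If $f(y)>\lambda_0$, the numerator is constant at nearby times. If $f(y)\le\lambda_0$, then $x>2x_0$ by \eqref{bulk}. Since $y$ is a local maximum, $f_t(y)\le\kappa f(y)/\sqrt y\le Kf(y)/\sqrt{x_0}$. In both cases the supremum exceeded $Q$ just before time $t$, a contradiction. Now let $\eta\to0$.
\end{proof}

The third principle concerns $N/\oM$, the mean excess energy of the particles beyond $x$. Both $N$ and $\oM$ can grow quickly when $a$ is large. The identity \eqref{second} prevents their ratio from doing so.

\begin{lemma}\label{lem:excess}
Let $\tau(t)=((t+2)\log(t+2))^{2/3}$. There is $C$, independent of $t_*$, such that
\[
N\le C(\vartheta(x)+t)\oM,\qquad N\le C(\tau(t)+x)\oM,\qquad E\le C(\tau(t)+x)^{3/2}\Phi .
\]
\end{lemma}

\begin{proof}
Let $\theta(t,x)>0$ grow at most linearly in $x$, and suppose that $1+\theta_x\ge0$ and
\begin{equation}\label{theta}
\theta_{xx}\le(1+\theta_x)\left(\frac{2\theta_x}\theta+\frac1{2x}\right),\qquad\theta_t\ge(1+\theta_x)\frac{\log(1+Kx)}{\sqrt x}.
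\end{equation}
We claim that $Z=\theta\oM-N$ stays non-negative if it is so initially. We have $Z(t,0)=\theta(t,0)-3\ge0$, and $Z\to0$ as $x\to\infty$. So a negative minimum of $Z$ over $[0,t_1]\times[0,\infty)$ would be attained with $t,x>0$. There $Z_t\le0$ and
\[
0=Z_x=(1+\theta_x)\oM-\theta m,\qquad0\le Z_{xx}=\theta_{xx}\oM-(1+2\theta_x)m-\theta m_x .
\]
Using $\sqrt xf_x=m_x-m/(2x)$ and the first condition in \eqref{theta}, we find
\[
-\sqrt x(\theta f_x+f)=Z_{xx}+\left\{(1+\theta_x)\left(\frac{2\theta_x}\theta+\frac1{2x}\right)-\theta_{xx}\right\}\oM\ge0 .
\]
Also $\theta f=(1+\theta_x)\oM/\sqrt x$. By \eqref{MN}, Lemma \ref{lem:upper} and the second condition,
\[
Z_t=\theta_t\oM-a(\theta f_x+f)-b\theta f+b\Phi\ge b\Phi>0 .
\]
This contradiction proves the claim.

For large $A$, the function $\theta=A\vartheta(x)+(1+A)\sqrt K\,t$ satisfies \eqref{theta}. It dominates $N/\oM$ initially by Remark \ref{lem:lower}.1. This gives the first bound.

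For the second, let $A\ge2$ be large and define $\phi$ by $\phi(0)=A+5$ and $1+\phi'=q$, where
\[
q(s)=A\sqrt{se^{1-s}}\quad(s\le1),\qquad q(s)=A\quad(s\ge1).
\]
Then $q\in C^1(0,\infty)$ is non-decreasing and $\phi\ge(A-1)s+5$. Also $\phi-s\phi'\ge\phi(0)-\int_0^1q'=5$. Take $\theta=\tilde\tau\phi(x/\tilde\tau)$, where $\tilde\tau=A_1\tau(t)$ and $A_1$ is large. The first condition in \eqref{theta} becomes
\[
\frac{q'}q\le\frac{2(q-1)}\phi+\frac1{2s}.
\]
For $s\ge1$ the left side vanishes and the right side is positive. For $s\le1$ the left side is $\frac1{2s}-\frac12$, and $2(q-1)/\phi\ge-\frac25$. So the first condition holds.

Since $q\le2A\min(\sqrt s,1)$, the right side of the second condition is at most $CA\tilde\tau^{-1/2}\log\tilde\tau$. The left side is at least $5\tilde\tau'$, which is larger if $A_1$ is large. Initially $\theta\ge(A-1)x+5\tilde\tau\ge N/\oM$. This gives the second bound.

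Finally $E/\oM=x+N/\oM$, and Jensen's inequality gives $\Phi\ge\oM(E/\oM)^{-1/2}$. Hence $E\le(x+N/\oM)^{3/2}\Phi$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:global}.}
In view of Section \ref{sec:local}, it suffices to continue a solution past any $t_*<\infty$. All constants below are uniform on $[0,t_*)$.

We first bound $T$. By Lemma \ref{lem:excess}, $N\le\theta\oM$ with $\theta=C\vartheta$. By Markov's inequality, half of the mass beyond $x$ lies in $[x,x+2\theta]$. For $x\ge x_0$ we have $\theta\le Cx$, so there is $y\ge x$ with
\[
f(y)\ge\frac{\oM(x)}{4\theta\sqrt{x+2\theta}}\ge\frac{\Phi(x)}{C\vartheta(x)} .
\]
Since $\Phi(x)\le x_0^{-1/2}$, the same lower bound holds for $\min(f(y),\lambda_0)$. Lemma \ref{lem:twopoint} now gives $T\le C\vartheta$ on $[x_0,\infty)$. On $[0,2x_0]$ we have $f\ge c$ by Lemma \ref{lem:twopoint} and \eqref{bulk}, and $\Phi\le C$ by Lemma \ref{lem:mass}. Thus $T\le C\vartheta$ everywhere.

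Lemma \ref{lem:mass} also gives $P\le C$ and $P_1\le C/\sqrt x$. By Section \ref{sec:coeff} and the bound on $T$, we get $a\approx x^{3/2}$ and $b\le Cx^{3/2}$ on $[0,2x_0]$. Local boundedness for \eqref{3d} then yields $f\le C$ on $[0,x_0]$.

On $[x_0,\infty)$ the zero order coefficient $\kappa/\sqrt x$ is bounded and $f$ vanishes at infinity. By \eqref{Wbarrier} we can compare $f$ with multiples of $e^{\pm Ct}W$. Hence $f\approx W$ uniformly on $[0,t_*)$. By \eqref{comparable}, $F$ is uniformly H\"older continuous on $\{|v|\le2\}$. Lemma \ref{lem:local}, applied at a time close to $t_*$, extends the solution. \qed

\section{The Entropy Dissipation, $D$, and Convergence to Maxwellian}\label{sec:entropy}

The quantity $d(y)$ in \eqref{Ddef} measures the distance, on $[y,\infty)$, from $f$ to the Maxwellian
\[
g_y(x)=f(y)e^{-(x-y)/T(y)} .
\]
The next two lemmas hold at any fixed time at which $D<\infty$.

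\begin{lemma}\label{lem:hardy}
For $y>0$,
\[
\sup_{x\ge y}\left(\sqrt f-\sqrt{g_y}\right)^2\le\frac{d(y)}4,\qquad\int_y^\infty\left(\sqrt f-\sqrt{g_y}\right)^2dx\le T(y)d(y).
\]
\end{lemma}

\begin{proof}
Write $T=T(y)$ and $\psi(s)=\sqrt{f(y+s)}\,e^{s/2T}-\sqrt{f(y)}$. Then $\psi(0)=0$ and
\[
\left(\sqrt f-\sqrt{g_y}\right)^2(y+s)=e^{-s/T}\psi(s)^2,\qquad\int_0^\infty e^{-s/T}\psi'^2ds=\frac{d(y)}{4T}.
\]
The first bound is Cauchy-Schwarz. The second is Hardy's inequality, $\int e^{-s/T}\psi^2\le4T^2\int e^{-s/T}\psi'^2$.
\end{proof}

\begin{lemma}\label{lem:fit}
There are $\lambda_1,D_0,C>0$, depending only on $K$ and $x_0$, such that the following hold.

{\rm(i)} If $y\le x_0$ and $d(y)\le\lambda_0$, then $f(y)\le\lambda_1$.

{\rm(ii)} If $D\le D_0$, there is $y\in[x_0/2,x_0]$ with $f(y),T(y)\in[C^{-1},C]$ and
\[
\sup_{[y,\infty)}f\le C,\qquad\int_y^\infty\left(\sqrt f-\sqrt{g_y}\right)^2dx\le CD .
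\]
In particular $\Phi(x)\le C(D+e^{-x/C})$ for $x\ge x_0$.
\end{lemma}

\begin{proof}
(i) By \eqref{bulk} and Lemma \ref{lem:hardy}, $g_y(x_1)\ge\lambda_0/4$ for some $x_1\ge2x_0$. As $g_y$ is a decreasing exponential, $g_y\ge f(y)^{1/4}(\lambda_0/4)^{3/4}$ on $[x_0,3x_0/2]$. But $g_y\le2f+\lambda_0$ there, and $f$ has unit mass. This bounds $f(y)$.

(ii) We have $\kappa d=j\sqrt y\,\Phi\,d/T$ and $P(x_0)\le1/x_0$. By Lemma \ref{lem:lower}(i) and \eqref{bulk}, there is $y\in[x_0/2,x_0]$ with $d(y)/T(y)\le CD$. Here $\frac15\le\Phi(y)\le\sqrt{2/x_0}$. By Cauchy-Schwarz and \eqref{bulk},
\[
\frac{d(y)}{T(y)}+\frac{\Phi(y)}{T(y)^2}=\int_y^\infty\frac{f_x^2}f\,dx\ge\frac{(2\lambda_0)^2}{\Phi(y)} .
\]
For small $D_0$ this forces $T(y)\le C$, and so $d(y)\le CD\le\lambda_0$. By (i), $f(y)\le\lambda_1$. The lower bounds on $f(y)$ and $T(y)$ follow from $fT=\Phi$. The rest is Lemma \ref{lem:hardy}.
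\end{proof}

Two things could spoil convergence. Energy could escape to infinite velocity, and entropy could concentrate at $v=0$, since the general bound in Lemma \ref{lem:mass} grows with time. We exclude the first with Lemma \ref{lem:excess}, and we bypass the second by truncating the entropy.

\medskip
\noindent{\it Proof of Theorem \ref{thm:relax}.}
We first prove convergence along a sequence. We have $\int_0^\infty D\,dt\le H(0)$, while $\int_0^\infty\tau^{-3/2}dt=\infty$. So there are $t_n\to\infty$ at which $\tau^{3/2}D\to0$. Let $g_n$ be the Maxwellian $g_y$ of Lemma \ref{lem:fit}(ii) at time $t_n$. By that lemma and Lemma \ref{lem:excess},
\begin{equation}\label{Etail}
E(\tau)\le C\tau^{3/2}\Phi(\tau)\le C\tau^{3/2}\left(D+e^{-\tau/C}\right),
\end{equation}
which tends to zero along $t_n$. Splitting the integral at $x=\tau$, we get
\[
\int_{x_0}^\infty(1+x)\sqrt x\left(\sqrt{f(t_n)}-\sqrt{g_n}\right)^2dx\le C\tau^{3/2}D+CE(\tau)+Ce^{-\tau/C}\to0 .
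\]
The parameters of $g_n$ lie in a compact set. So a subsequence of $f(t_n)$ converges on $[x_0,\infty)$, in $L^1((1+x)\sqrt x\,dx)$, to an exponential $g_\infty$. The argument applies with any smaller $x_0$, and the limit must be the same exponential. By uniform integrability near $x=0$, the convergence holds on $[0,\infty)$. Thus $g_\infty$ has mass $1$ and energy $3$, and $g_\infty=f_\mu$.

Now fix $\lambda\ge\max(3,\lambda_1)$ which also exceeds the bound on $f$ in Lemma \ref{lem:fit}(ii). Let
\[
\mathcal H(t)=\int_0^\infty\sqrt x\left\{U_\lambda(f)-U_\lambda(f_\mu)-U_\lambda'(f_\mu)(f-f_\mu)\right\}dx .
\]
The expression in braces lies between $(\sqrt f-\sqrt{f_\mu})^2$ and $C(1+x)(f+f_\mu)$. Hence $\mathcal H\to0$ along our subsequence. By the conservation laws, $\mathcal H'$ is the right side of \eqref{Hlambda}. We claim that
\begin{equation}\label{almost}
\mathcal H'\le CD .
\end{equation}

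If $D>D_0$, this holds because $\mathcal H'\le\frac K2\int\min(f,\lambda)\le\frac K2(\lambda+1)$. Let $D\le D_0$. Where $f(y)\le\lambda$, the bracket in \eqref{Hlambda} is non-positive, since
\[
f(y)^2=\left(\int_y^\infty{\bf 1}_{f<\lambda}f_x\,dx\right)^2\le\Phi(y)\int_y^\infty{\bf 1}_{f<\lambda}\frac{f_x^2}f\,dx .
\]
Where $f(y)>\lambda$, Lemma \ref{lem:fit} gives first $y<x_0$ and then $d(y)>\lambda_0$. There the bracket is at most $\lambda d(y)/\lambda_0$. This proves \eqref{almost}.

It follows that $\mathcal H(t)\le\mathcal H(t_n)+C\int_{t_n}^\infty D$ for $t\ge t_n$. So $\mathcal H(t)\to0$, and $F(t)\to\mu$ in $L^1$. As $F(t)$ and $\mu$ have the same energy, Scheff\'e's lemma supplies the weight $|v|^2$. \qed

\section{The Suprathermal Halo and Slow Relaxation}\label{sec:halo}

In this section $F_0\le1$ and $H(0)\le H_0$. By Lemma \ref{lem:mass}, $P$ and $\Phi$ are bounded for all time by a constant depending only on $K$.

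We first compare the entropy with the energy of the fast particles. Inequalities between entropy and dissipation with a remainder at high velocity were used to prove upper bounds in \cite{TV,CDH}. We will use one to prove a lower bound.

\begin{lemma}\label{lem:EI}
There is $C_*\ge1$, depending only on $K$, such that for all $L\ge1$,
\[
E(L)\le4H+C_*e^{-L/C_*},\qquad H\le C_*\left(L^{3/2}D+E(L)+e^{-L/C_*}\right).
\]
\end{lemma}

\begin{proof}
The first bound follows on integrating Young's inequality
\[
\tfrac14xf\le\{f\log(f/f_\mu)-f+f_\mu\}+f_\mu e^{x/4}
\]
against $\sqrt x\,dx$ over $[L,\infty)$. For the second we may assume $D\le D_0$, since $H\le1$. Take $y$ from Lemma \ref{lem:fit}(ii), and write $g=g_y$ and $\bar T=T(y)$. We need to extend the estimate for $\sqrt f-\sqrt g$ to $x<y$.

Let $0<x<y$. By Lemma \ref{lem:lower}(i) and the bound on $P$, there is $z\in[x/2,x]$ with
\[
\int_z^\infty f\left(\frac{f_x}f+\frac1{T(z)}\right)^2=\frac{d(z)}{T(z)}\le Cx^{-3/2}D .
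\]
The integral of $f_x+f/T(z)$ over $[y,\infty)$ equals $\Phi(y)(1/T(z)-1/\bar T)$. So Cauchy-Schwarz gives $(1/T(z)-1/\bar T)^2\le Cx^{-3/2}D$. As $\Phi$ is bounded, we may replace $T(z)$ by $\bar T$ in the integral above. The function $\psi=\sqrt{f/g}$ therefore satisfies $\psi(y)=1$ and $\int_x^y\psi'^2\le Cx^{-3/2}D$. Summing over dyadic intervals gives $|\psi(x)-1|\le Cx^{-1/4}\sqrt D$. Hence
\[
\left(\sqrt f-\sqrt g\right)^2\le CD/\sqrt x\qquad\text{on }(0,y].
\]
With Lemma \ref{lem:fit}(ii), this also gives $\log^+(f/g)\le C(1+x+|\log x|)$ for all $x>0$.

The function $\log(f_\mu/g)$ is affine, and $f$ and $f_\mu$ have the same mass and energy. Therefore
\begin{align*}
H&\le\int_0^\infty\sqrt x\,\{f\log(f/g)-f+g\}\,dx\\
&\le C\int_0^\infty\sqrt x\,(1+x+|\log x|)\left(\sqrt f-\sqrt g\right)^2dx .
\end{align*}
The part $x\le y$ is at most $CD$, and the part $y\le x\le L$ is at most $CL^{3/2}D$. The part $x\ge L$ is at most $CE(L)+Ce^{-L/C}$.
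\end{proof}

The next lemma is the induction step. Suppose that some energy lies beyond $x=R$. Friction needs a time of order $R^{3/2}/\log R$ to bring it down, and until then the entropy cannot become too small. So $D/H$ is small much of the time, and by Lemma \ref{lem:EI} the entropy then resides at high velocities. This makes $T$ large there. By Lemma \ref{lem:lower}(ii) the diffusion is then strong, and it carries part of the energy beyond $2R$.

\begin{lemma}\label{lem:step}
Let $0<\alpha<3/5$. There are $R_0$ and $C_1\ge1$, depending only on $K$ and $\alpha$, with the following property. Let $R\ge R_0$ and $\log R\le\ell\le R^\alpha$, and put $\Delta=R^{3/2}/(4\log R)$. If $N(t_0,R)\ge e^{-\ell}$, then $N(t,R/2)\ge e^{-\ell}$ for $t_0\le t\le t_0+\Delta$, and
\[
N(t_0+\Delta,2R)\ge\exp\left(-\ell-C_1(\log R)^{5/3}\ell^{2/3}\log\ell\right).
\]
\end{lemma}

\begin{proof}
We take $t_0=0$, and we increase $R_0$ whenever needed.

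{\it Step 1: removing the friction.} On $[R/2,8R]$, Lemma \ref{lem:upper} gives $b\Phi\le b\oM/\sqrt x\le w\oM$, where $w=2\log R/\sqrt R$. Note that $w\Delta=R/2$. Let
\[
\tilde N(t,x)=N(t,x-wt),\qquad0\le t\le\Delta,\quad R\le x\le8R .
\]
We have $N_x=-\oM$ and $N_{xx}=\sqrt xf$, and $a$ increases with $x$. So \eqref{MN} gives
\begin{equation}\label{heat}
\tilde N_t\ge\frac{a(t,R/2)}{\sqrt{8R}}\,\tilde N_{xx}\ge0 .
\end{equation}
In particular $N(t,R/2)\ge\tilde N(t,R)\ge e^{-\ell}$, which is the first assertion. Also $N(\Delta,2R)\ge\tilde N(\Delta,4R)\ge\tilde N(t,4R)$. It therefore suffices to bound $\tilde N(t,4R)$ from below at one time $t\le\Delta$.

{\it Step 2: locating the entropy.} Since $E\ge N$, Lemma \ref{lem:EI} gives $e^{-\ell}/8\le H\le1$ on $[0,\Delta]$. As $H'=-D$, we get $\int_0^\Delta D/H\,dt\le2\ell$. Hence $D\le4\ell H/\Delta$ on a set $G\subset[0,\Delta]$ of measure at least $\Delta/2$. Choose
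\[
L=\left(\frac\Delta{16C_*\ell}\right)^{2/3}=\frac R{(64C_*\ell\log R)^{2/3}}\le\frac R2 .
\]
Then $C_*L^{3/2}D\le H/4$ on $G$. Because $\alpha<3/5$, the ratio $L/\ell$ is as large as we like when $R_0$ is large. So the exponential terms in Lemma \ref{lem:EI}, at $L$ and at $L/2$, are negligible compared with $H$. We obtain
\begin{equation}\label{located}
E(L)\ge\frac H{2C_*},\qquad E(L/2)\le5H\qquad\text{on }G .
\end{equation}
If $E(8R)\ge\frac12E(L)$ at some $t\in G$, then
\[
\tilde N(t,4R)\ge N(t,4R)\ge\tfrac12E(8R)\ge\frac{e^{-\ell}}{64C_*},
\]
and we are done. So we may assume that $\int_L^{8R}xm\ge H/(4C_*)$ at every time in $G$.

{\it Step 3: the diffusion is large.} At such times, by this assumption and \eqref{located},
\[
\Phi(L)\ge\frac{H}{4C_*(8R)^{3/2}},\qquad\Phi(L/2)\le\frac{5H}{(L/2)^{3/2}} .
\]
The size of $H$ cancels in the ratio. Since $1/T=-\Phi_x/\Phi$ and $\ell\ge\log R$,
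\[
\int_{L/2}^L\frac{dx}T=\log\frac{\Phi(L/2)}{\Phi(L)}\le\log(C\ell\log R)\le3\log\ell .
\]
Let $I\subset[L/2,L]$ be the set from Lemma \ref{lem:lower}(ii). By Cauchy-Schwarz,
\[
a(t,R/2)\ge\int_I\kappa T\,dx\ge\frac1{16L}\,\frac{|I|^2}{\int_IT^{-1}dx}\ge\frac L{768\log\ell}\qquad\text{for }t\in G .
\]

{\it Step 4: spreading.} Let $\sigma(t)=(8R)^{-1/2}\int_0^ta(s,R/2)\,ds$. By Step 3,
\[
\sigma(\Delta)\ge\frac{cL\Delta}{\sqrt R\,\log\ell}\ge\sigma_*:=\frac{c'R^2}{(\log R)^{5/3}\ell^{2/3}\log\ell}.
\]
With $\sigma$ as the time variable, \eqref{heat} says that $\tilde N$ is a non-negative supersolution of the heat equation on $[R,8R]$. It is at least $e^{-\ell}$ at $x=R$. The function
\[
e^{-\ell}\left\{\operatorname{erfc}\left(\frac{x-R}{2\sqrt\sigma}\right)-\operatorname{erfc}\left(\frac{7R}{2\sqrt\sigma}\right)\right\}
\]
is a subsolution. It is at most $e^{-\ell}$, and it vanishes at $x=8R$ and initially for $x>R$. So it lies below $\tilde N$. Evaluate at $x=4R$ and at the time when $\sigma=\sigma_*$. With $\xi=R/(2\sqrt{\sigma_*})\ge1$ we get
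\[
\tilde N(t,4R)\ge e^{-\ell}\{\operatorname{erfc}(3\xi)-\operatorname{erfc}(7\xi)\}\ge e^{-\ell-16\xi^2}.
\]
Since $16\xi^2=4R^2/\sigma_*$, this is the second assertion.
\end{proof}

Each doubling of $R$ thus adds a sublinear power of $\ell$ to $\ell$. It remains to iterate.

\medskip
\noindent{\it Proof of Theorem \ref{thm:slow}.}
Fix $\gamma/2<\alpha<3/5$ and let $R=V^2/2$. If $V_0$ is large, \eqref{seed} gives $N(0,R)\ge R\,\oM(0,2R)\ge\exp(-R^\alpha)$. Put $R_n=2^nR$, $t_0=0$, $\ell_0=R^\alpha$ and
\[
t_{n+1}=t_n+\frac{R_n^{3/2}}{4\log R_n},\qquad\ell_{n+1}=\ell_n+C_1(\log R_n)^{5/3}\ell_n^{2/3}\log\ell_n .
\]
If $V_0$ is large, then $C_1(\log R_n)^{8/3}R_n^{2\alpha/3}\le(2^\alpha-1)R_n^\alpha$ for all $n$. By induction, $\log R_n\le\ell_n\le R_n^\alpha$. So Lemma \ref{lem:step} applies at every stage, and
\begin{equation}\label{iterated}
N(t,R_n/2)\ge e^{-\ell_n}\qquad\text{for }t_n\le t\le t_{n+1}.
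\end{equation}
Since $\log\ell\le27\ell^{1/27}$, the increment of $\ell_n$ is at most $C(\log R_n)^{5/3}\ell_n^{19/27}$. By concavity,
\[
\ell_{n+1}^{8/27}\le\ell_n^{8/27}+C(\log R_n)^{5/3}.
\]
Summing gives $\ell_n^{8/27}\le\ell_0^{8/27}+C(\log R_n)^{8/3}$, that is, $\ell_n\le C(R^\alpha+(\log R_n)^9)$.

For $n\ge1$ and $t_n\le t\le t_{n+1}$ we have $t\approx R_n^{3/2}/\log R_n$. Hence $R_n\approx(t\log t)^{2/3}$ and $\ell_n\le C(\log t)^9$ when $t$ is large. By Lemma \ref{lem:excess}, replacing $N$ by $\oM$ in \eqref{iterated} costs only a power of $t$. As $R_n/2\ge t^{2/3}$ for large $t$, this proves \eqref{halo}.

The mass of $\mu$ in $\{|v|\ge t^{1/3}\}$ is $O(\exp(-t^{2/3}/4))$, which gives the lower bound on $\|F(t)-\mu\|_{L^1}$. Finally, \eqref{halo} gives $\int\exp(|v|^\beta)F\,dv\ge\exp(t^{\beta/3}-C(\log t)^9)\to\infty$. \qed

\medskip
\noindent{\bf Remark \ref{lem:step}.1}. For the same solutions, Lemma \ref{lem:EI} with $L=\tau$ and \eqref{Etail} give $H\le C\tau^{3/2}D+Ce^{-\tau/C}$. Hence $H(t)\le C(\log t)^{-c}$ for large $t$. We have not closed the gap between this bound and \eqref{halo}. The large data problem without isotropy, where Penrose stability may be lost along the flow, is also left open.

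\end{document}
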